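\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann} \DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr} \DeclareMathOperator{\Sym}{Sym}
\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
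\newcommand{\cR}{\mathcal{R}}
\let\le=\leqslant \let\leq=\leqslant
\let\ge=\geqslant \let\geq=\geqslant

\begin{document}

\title{Completely faithful Iwasawa modules in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime and let $G$ be any compact $p$-adic analytic group without non-trivial finite normal subgroups. We give a necessary and sufficient condition for a pure $\Lambda_G$-module of arbitrary codimension to be completely faithful. Ardakov obtained such a criterion in codimension one, for $p\geq5$ and $G=H\times\Zp$ with $H$ split semisimple: there the only obstruction is central torsion. In general there are exactly two further obstructions, which come from the abelian and the simple minimal ideals of the Lie algebra. We also compute the centre of the ring of fractions of $\Lambda_G$ for every $G$, and list the prime c-ideals of $\Lambda_G$ for every uniform $G$.
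\end{abstract}

\maketitle

\section{Introduction}

\subsection{Iwasawa algebras}
Fix a prime $p$ and a compact $p$-adic analytic group $G$, with Lie algebra $\cL(G)$ over $\Qp$. We write
\[\Lambda_G:=\varprojlim_{N\triangleleft_oG}\Zp[G/N]\quad\mbox{and}\quad\Omega_G:=\Lambda_G/p\Lambda_G.\]
When $G$ is abelian, every finitely generated torsion $\Lambda_G$-module has a non-zero annihilator. When $G$ is not abelian, such a module can be faithful, and so can all of its subquotients of the same dimension. This paper determines when that happens.

\subsection{Completely faithful modules}
Modules are left modules. The \emph{grade}, or codimension, of a finitely generated $\Lambda_G$-module $M$ is
\[j(M):=\inf\{i:\Ext^i_{\Lambda_G}(M,\Lambda_G)\neq0\}.\]
Thus $M$ is torsion if $j(M)\geq1$ and pseudo-null if $j(M)\geq2$. It is \emph{pure of grade $j$} if all of its non-zero submodules have grade $j$. Let $q_j$ be the quotient functor from finitely generated modules to finitely generated modules modulo those of grade $>j$. We call $q_j(M)$ \emph{completely faithful} if $\Ann(X)=0$ whenever $q_j(X)$ is isomorphic to a non-zero subquotient of $q_j(M)$. For $j=1$ this is the definition used by Coates, Schneider and Sujatha \cite[\S5]{CSS}.

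Our starting point is the following theorem of Ardakov \cite[Theorem 1.3]{A1}. Suppose that $p\geq5$ and $G=H\times Z$, where $Z\cong\Zp$, $H$ is torsionfree and $\cL(H)$ is split semisimple. If $M$ is pure of grade one, then $q_1(M)$ is completely faithful exactly when $M$ has no $\Lambda_Z$-torsion. For solvable groups there are results about modules which are finitely generated over $\Lambda_H$, where $G/H\cong\Zp$. Venjakob \cite[Theorem 6.3]{V2} proved that these are completely faithful if $G$ is a non-abelian group $\Zp\rtimes\Zp$, and Lim \cite[Theorem 3.3]{Lim} extended this to certain extensions of such groups.

\subsection{The criterion}\label{Main}
Our main result makes no assumption on $p$, on $\cL(G)$ or on the grade.

\begin{thm}
Let $G$ be a compact $p$-adic analytic group with no non-trivial finite normal subgroup, and let $Z$ be the centre of an open normal uniform subgroup of $G$. Let $M$ be a finitely generated $\Lambda_G$-module which is pure of grade $j$. Then $q_j(M)$ is completely faithful if and only if the following conditions hold.
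\begin{enumerate}[{(}a{)}]
\item $M$ is torsionfree over $\Lambda_Z$.
\item $M^N=0$ for each closed subgroup $N$ such that $\cL(N)$ is a non-central abelian minimal ideal of $\cL(G)$.
\item For each closed subgroup $S$ such that $\cL(S)$ is a simple ideal of $\cL(G)$, no non-zero $\Lambda_S$-submodule of $M$ is finitely generated over $\Zp$.
\end{enumerate}
Conditions (b) and (c) are automatic for ideals of dimension greater than $j$.
\end{thm}

\begin{cor}
Keep the hypotheses of the theorem.
\begin{enumerate}[{(}a{)}]
\item If $j=1$, then $q_1(M)$ is completely faithful if and only if $M$ is torsionfree over $\Lambda_Z$ and $M^C=0$ for each closed subgroup $C$ whose Lie algebra is a non-central one-dimensional ideal of $\cL(G)$.
\item Let $r\leq\infty$ be the least dimension of a non-central minimal ideal of $\cL(G)$. If $j<r$, then $q_j(M)$ is completely faithful if and only if $M$ is torsionfree over $\Lambda_Z$. If $r$ is finite, this fails for some $M$ with $j=r$.
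\end{enumerate}
\end{cor}

Both statements are proved in \S\ref{Proof}. In particular, Ardakov's criterion is valid as it stands precisely when $\cL(G)$ has no non-central one-dimensional ideal. This includes all reductive, all nilpotent and all perfect Lie algebras. For torsionfree open subgroups of $\GL_n(\Zp)$ it remains valid in every grade below $n^2-1$.

The hypothesis on $G$ cannot be removed. If $F\neq1$ is a finite normal subgroup, then the non-zero ideals generated by $F-1$ and by $\sum_{f\in F}f$ have product zero, so no non-zero object is completely faithful.

\subsection{Selmer groups}
Let $A$ be an abelian variety over a number field $F$, let $F_\infty=F(A_{p^\infty})$, and suppose that $G=\Gal(F_\infty/F)$ is torsionfree. By Faltings' semisimplicity theorem $\cL(G)$ is reductive. So if the dual Selmer group $X$ of $A$ over $F_\infty$ is torsion and has no non-zero pseudo-null submodule, then $q_1(X)$ is completely faithful if and only if $X$ has no central torsion. We do not address the arithmetic question of whether such torsion occurs; see \cite[\S8]{CSS} and \cite{BZ} for elliptic curves.

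For some other towers only $p$-torsion matters. If $G$ is torsionfree and open in $\Zp^2\rtimes\GL_2(\Zp)$, as in the Kummer theory of elliptic curves, then $Z=1$ and $r=2$. Hence every pure module of grade one without $p$-torsion is completely faithful, whether or not it is finitely generated over a smaller Iwasawa algebra.

\subsection{Centres of skewfields and prime c-ideals}\label{Second}
Write $Q(R)$ for the classical ring of fractions of $R$. A \emph{c-ideal} is a non-zero reflexive two-sided ideal. Venjakob \cite[Question 6.4]{V2} asked about the centre of the skewfield of fractions of an Iwasawa algebra. In \cite[Theorem 1.5]{A1} this centre is found for the split semisimple groups $H$ above, and the prime c-ideals are found for $H$ and $H\times\Zp$. We treat all Lie algebras. Let $\Phi_m$ be the $m$-th cyclotomic polynomial.

\begin{thm}
Let $G$ be a compact $p$-adic analytic group.
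\begin{enumerate}[{(}a{)}]
\item Every central element of $Q(\Lambda_G)$ is a quotient of central elements of $\Lambda_G$. If $G$ is uniform with centre $Z$, then the centre of $Q(\Lambda_G)$ is $Q(\Lambda_Z)$.
\item If $G$ is uniform with centre $Z$, then the prime c-ideals of $\Lambda_G$ are the ideals $w\Lambda_G$, where either $w$ is an irreducible element of $\Lambda_Z$, or $w=\Phi_{p^i}(c)$ for some $i\geq0$ and some $c\in G\setminus G^p$ which topologically generates a non-central normal subgroup.
\end{enumerate}
\end{thm}

See \S\ref{Centre} and \S\ref{Cideals} for the proof.

\subsection{Methods and related work}
The proof of Theorem \ref{Main} has two halves. In \S\ref{SecInner} and \S\ref{SecPrimes} we show that every non-zero prime ideal is of one of three kinds, corresponding to (a), (b) and (c). In \S\ref{SecMod} we show that an unfaithful subquotient of full dimension forces an unfaithful submodule. In grade one, over a maximal order, the second half follows from Chamarie's decomposition theorem \cite{Ch}, as in \cite{A1}. That theorem does not apply in higher grade.

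The first half is related to the conjecture that faithful primes are controlled by the centre. Cases of it are due to Ardakov \cite{A3} for nilpotent groups in characteristic $p$, and to Jones \cite{J} and Jones and Woods \cite{JW} for nilpotent groups in characteristic zero. Mann \cite{M1,M2}, building on \cite{AW}, treated primes of infinite codimension in types $A$ and $D$. From \cite{A2,A3} we take the strategy of passing to a controlling subgroup of a prime which does not split, and of studying high $p$-power iterates of an automorphism. Double commutator conditions like the one in \S\ref{Nilp} appear in \cite{J,JW}. In place of the Mahler expansions of those papers we use spectral radii, together with an equivariant form of the $X$-inner automorphisms from the theory of crossed products \cite{P}. Microlocalisation was applied to ideals of Iwasawa algebras in \cite{AWZ}, and Proposition \ref{Abelian} is close in spirit to \cite{A4}.

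\section{Preliminaries}

\subsection{Uniform groups}\label{Unif}
We refer to \cite{DDMS} and \cite{AB2} for the following facts. The ring $\Lambda_G$ is compact and Noetherian, submodules of finitely generated modules are closed, and $\Lambda_G$ is flat over $\Lambda_H$ for each closed subgroup $H$.

Let $G$ be uniform. Then $L_G:=\log G$ is a Lie lattice in $\fg:=\cL(G)$, and we put $G_n:=G^{p^n}=\exp(p^nL_G)$ for $n\geq0$. Under $\log$, the cosets of $G_n$ correspond to those of $p^nL_G$. Writing $(a,b)=aba^{-1}b^{-1}$, we have $(G_m,G_n)\subseteq G_{m+n+1}$. Each subalgebra $\fh$ of $\fg$ defines a uniform subgroup $H=\exp(\fh\cap L_G)$, with $H_n=H\cap G_n$. We call such subgroups \emph{isolated}. If $\fh$ is an ideal, then $H$ is normal and $G/H$ is uniform. For $\xi\in L_G$ and $g=\exp x\in G$, put
\[\phi_\xi(g):=\xi-\Ad(g)\xi=[\xi,x]+\tfrac1{2!}[x,[\xi,x]]+\cdots.\]
This lies in $p^nL_G$ if $g\in G_n$. The Campbell--Hausdorff formula gives
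\begin{equation}\label{BCH}
\log\big((\exp(p^m\xi),g)\big)\equiv p^m\phi_\xi(g)\mod p^{2m}L_G.
\end{equation}

The rings $\Lambda_G$ and $\Omega_G$ are local domains. The graded ring of $\Omega_G$ for the powers of its maximal ideal is a polynomial ring over $\Fp$, and $g-1$ has degree $p^n$ when $g\in G_n\setminus G_{n+1}$. If $(G,G)\subseteq G_2$, then the corresponding graded ring of $\Lambda_G$ is $\Fp[X_0,\ldots,X_d]$, where $X_0$ is the symbol of $p$ and $X_i$ is that of $g_i-1$, for a minimal generating set $g_1,\ldots,g_d$ \cite[\S3]{V1}. A complete filtration with Noetherian graded ring is Zariskian, and so satisfies the Artin--Rees lemma \cite[Chapter II]{LVO}.

\subsection{Grade}\label{Grade}
By a \emph{lattice} we mean a non-zero $\Lambda_G$-module which is free of finite rank over $\Zp$. A closed subgroup $N$ \emph{acts finitely} on a module $M$ if $\Lambda_N/\Ann_{\Lambda_N}(M)$ is finitely generated over $\Zp$. The ring $\Lambda_G$ is Auslander--Gorenstein, and for finitely generated modules we have the following standard properties; see \cite[\S5]{AB2} and \cite{V1}.
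\begin{enumerate}[{(G}1{)}]
\item $j(M)=\min\{j(M'),j(M/M')\}$ for each submodule $M'$.
\item In a descending chain of submodules of $M\neq0$, only finitely many factors have grade $j(M)$. Hence the cokernel of an injective endomorphism of $M$ has grade $>j(M)$.
\item Grade is preserved by restriction to open subgroups, by induction from closed subgroups, and by tensoring over $\Zp$ with a lattice. Purity is preserved by restriction to open subgroups.
\item If a closed normal subgroup $N$ acts finitely on $M$, then $j(M)\geq\dim N$.
\end{enumerate}
For (G4), note that $M$ is a quotient of a module induced from a $\Lambda_N$-module which is finitely generated over $\Zp$.

\subsection{Control}\label{Control}
For an ideal $I$ of $\Lambda_G$ and a closed subgroup $H$ put $I_H:=I\cap\Lambda_H$. We say that $H$ \emph{controls} $I$ if $I=I_H\Lambda_G$. The next lemma is essentially known; compare \cite{A2}, \cite[\S5]{A3} and \cite{P}.

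\begin{lem}
Let $I$ be a two-sided ideal and $P$ a prime ideal of $\Lambda_G$.
\begin{enumerate}[{(}a{)}]
\item If open normal subgroups $V_1,V_2,\ldots$ control $I$, then so does $\bigcap V_n$.
\item If $H$ is closed and normal, then the minimal primes over $P_H$ form a single $G$-orbit, with intersection $P_H$.
\item If $V$ is open and normal, then $Q(\Lambda_G/P)$ is obtained by inverting the regular elements of $\Lambda_V/P_V$. In particular, $I\supsetneq P$ implies $I_V\supsetneq P_V$.
\item If $P_V$ is prime for all open normal $V$, then $P_H$ is prime for all closed normal $H$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) An open normal subgroup $V$ controls $I$ exactly when $I$ is stable under the projection $\Lambda_G=\bigoplus\Lambda_Vg\to\Lambda_V$. Composing projections, we may assume that the $V_n$ decrease. Put $H=\bigcap V_n$. The compact sets $I_{V_n}$ decrease to $I_H$. So for each open ideal $\fa$ we have $I_{V_n}\subseteq I_H+\fa$ for large $n$, whence $I\subseteq I_H\Lambda_G+\fa$. Finally, $I_H\Lambda_G$ is closed.

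(b) If $\fa$ is a $G$-stable ideal of $\Lambda_H$, then $\fa\Lambda_G$ is two-sided. So if $P_H$ contains a product of $G$-stable ideals, it contains one of them. Apply this to the intersections of the orbits of minimal primes over $P_H$.

(c) These regular elements form a $G$-stable Ore set in the semiprime ring $\Lambda_V/P_V$, and hence an Ore set in $\Lambda_G/P$. In a prime Noetherian ring, an Ore set not containing zero consists of regular elements. The localisation is Artinian, so it is the simple ring $Q(\Lambda_G/P)$.

(d) Some open normal $V\supseteq H$ fixes each minimal prime over $P_H$. Apply (b) to $P_V$.
\end{proof}

We will also need a result of Jones \cite[Theorem 2.8]{J}. It is stated there after inverting $p$, which makes no difference because $\Lambda_G$ is flat over $\Lambda_Z$.

\begin{prop}
Let $G$ be uniform with centre $Z$, and let $\fp$ be a prime ideal of $\Lambda_Z$ with $p\notin\fp$. Then $\Lambda_G/\fp\Lambda_G$ is a domain.
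\end{prop}

\subsection{Spectral radii}\label{Radius}
Let $H$ be uniform, and let $(A,\fa)$ be either $\Omega_H$ with its maximal ideal or $\Lambda_H$ with the ideal $p\Lambda_H$. A finitely generated $A$-module $B$ has a norm, with $\|b\|=p^{-i}$ for $b\in\fa^iB\setminus\fa^{i+1}B$. By the Artin--Rees lemma, the norm of a submodule is equivalent to the norm induced from $B$. For a bounded additive map $T:B\to B$ put
\[\rho(T\mid B):=\lim_{k\to\infty}\|T^k\|^{1/k}.\]
This only depends on the equivalence class of the norm.

\begin{lem}
\begin{enumerate}[{(}a{)}]
\item If $B'$ is a $T$-stable submodule of $B$, then
\[\rho(T\mid B)=\max\{\rho(T\mid B'),\rho(T\mid B/B')\}.\]
\item Let $X\subseteq Y$ be finitely generated $\Lambda_H$-modules. Let $T$ be an additive endomorphism of $Y$ which preserves $X$ and is bounded on the $\Omega_H$-modules $X/pX$ and $Y/pY$. Then $\rho(T\mid X/pX)\leq\rho(T\mid Y/pY)$.
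\item If $x$ lies in a factor ring $B$ of $A$ and $\|x^k\|^{1/k}\to0$, then $x$ is nilpotent.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The inequality $\geq$ is clear. For the other, after replacing $T$ by a power, it suffices to show that $\rho(T\mid B)\leq\lambda$ if $T$ has norm at most $\lambda$ for the induced norms on $B'$ and $B/B'$. Given $x_0\in B$, write successively $Tx_{i-1}=x_i+y_i$ with $y_i\in B'$ and $\|x_i\|\leq\lambda\|x_{i-1}\|$. Then $T^kx_0=x_k+\sum_{i=1}^kT^{k-i}y_i$ has norm at most $\max\{\lambda,\|T\|\}\lambda^{k-1}\|x_0\|$.

(b) For large $i$ we have $X\cap p^iY\subseteq pX$. So the images of the $X\cap p^iY$ form a finite $T$-stable filtration of $X/pX$, whose factors are subquotients of $Y/pY$, compatibly with $T$. Apply (a).

(c) Since $B$ is Noetherian, right multiplication by $x$ is injective on $Bx^m$ for some $m$. By the Artin--Rees lemma there is $c>0$ with $\|bx\|\geq c\|b\|$ for all $b\in Bx^m$. Thus $\|x^{m+k}\|\geq c^k\|x^m\|$ for all $k$, which forces $x^m=0$.
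\end{proof}

\section{Inner elements}\label{SecInner}

\subsection{The subgroups $E_n$}\label{En}
In \S\S\ref{En}--\ref{Growth}, $G$ is uniform, $H$ is an isolated normal subgroup, and $R$ is the factor ring of $\Lambda_H$ by a $G$-stable ideal. Let $R_n$ be the image of $\Lambda_{H_n}$ in $R$. We assume that $R_n$ is prime for all $n\geq0$. By Lemma \ref{Control}(c), the simple Artinian ring $Q_n:=Q(R_n)$ is a subring of $Q(R)$. We write $x\mapsto\gamma(x)$ for the conjugation action of $\gamma\in G$ on $Q(R)$, and define
\[E_n:=\{g\in H:u^{-1}g\mbox{ is fixed by }G_n\mbox{ for some }u\in Q_n^\times\}.\]
Since $G$ preserves $Q_n$, this is a normal subgroup of $G$. It contains $H_n$.

\begin{lem}
$E_n$ controls the kernel of $\Lambda_H\to R$.
\end{lem}
\begin{proof}
Regard $Q(R)$ as a module for the ring of operators generated by $G_n$ and by left and right multiplications by $Q_n$. For $h\in H$ the subspace $Q_nh$ is a submodule, because $(G_n,H)\subseteq H_n$. It is simple because $Q_n$ is a simple ring.

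Suppose that $\theta:Q_nh\to Q_nh'$ is an isomorphism. Then $\theta(h)=vh'$ with $v\in Q_n^\times$, and for $\gamma\in G_n$ we have
\[\gamma(vh')=\theta(\gamma(h))=\gamma(h)h^{-1}vh'.\]
So $G_n$ fixes $h^{-1}vh'\in Q_n^\times h^{-1}h'$, and $h^{-1}h'\in E_n$. Thus the semisimple modules $\sum_{h\in E_ng}Q_nh$, for distinct cosets $E_ng$, have no simple constituent in common. Their sum is therefore direct, which proves the lemma.
\end{proof}

\subsection{Lemma}\label{Ideals}
\emph{Let $g\in E_n$, and let $u$ be as in the definition of $E_n$. Then $uxu^{-1}=gxg^{-1}$ for all $x\in R_n$. The sets $J:=R_n\cap uR_n$ and $J':=u^{-1}J$ are $G_n$-stable two-sided ideals of $R_n$ containing regular elements, and}
\begin{equation}\label{Twist}
\gamma(ux)=(\gamma,g)\,u\,\gamma(x)\quad\mbox{for all }\gamma\in G_n,\ x\in J'.
\end{equation}
\begin{proof}
Write $z:=u^{-1}g=s^{-1}a=bt^{-1}$ with $a,b,s,t\in R$. An element $x\in R$ commutes with $z$ if and only if $sxb=axt$. This closed linear condition holds on $H_n$, and hence on $R_n$. The first assertion follows, and so $uR_n=R_nu$. Since $u=gz^{-1}$, we have $\gamma(u)=(\gamma,g)u$ with $(\gamma,g)\in H_n$. This gives \eqref{Twist} and the stability of $J$ and $J'$. Writing $u$ as a right fraction over $R_n$, its numerator and denominator are regular elements of $J$ and $J'$ respectively.
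\end{proof}

\subsection{The main estimate}\label{Growth}
Let $\fm_n$ be the maximal ideal of $\Omega_{H_n}$.

\begin{prop}
Let $g\in E_n$ and $\xi\in L_G$, and put $h=\exp\phi_\xi(g)\in H$. Then, for the $\fm_0$-adic norm on $R/pR$,
\[\lim_{k\to\infty}\|(h-1)^k\|^{1/k}\leq p^{-p^n}.\]
\end{prop}
\begin{proof}
Put $\lambda=p^{-p^n}$ and $\gamma=\exp(p^n\xi)$. Until the last step we use $\fm_n$-adic norms. Since $\gamma$ centralises $H_n/H_{2n+1}$, the operator $\gamma-1$ maps $\Omega_{H_n}$ into $\fm_n^{p^{n+1}}$. It therefore maps $\fm_n^i$ into $\fm_n^{i-1+p^{n+1}}\subseteq\fm_n^{i+p^n}$, and so has norm at most $\lambda$ on $R_n/pR_n$.

Take $u,J,J'$ as in Lemma \ref{Ideals}. By Lemma \ref{Radius}(b), $\gamma-1$ has spectral radius at most $\lambda$ on both $J/pJ$ and $J'/pJ'$. Multiplication by $u$ is an isometry $J'/pJ'\to J/pJ$, since it is bijective and semilinear for conjugation by $g$. Let $\gamma'$ be the operator $ux\mapsto u\gamma(x)$ on $J/pJ$. Fix $\mu$ with $\lambda<\mu<1$. As we are in characteristic $p$, the operators
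\[\gamma^{p^k}-1=(\gamma-1)^{p^k}\quad\mbox{and}\quad(\gamma')^{p^k}-1=(\gamma'-1)^{p^k}\]
have norm at most $\mu^{p^k}$ on $J/pJ$ for large $k$.

Put $c_k=(\gamma^{p^k},g)\in H_n$. By \eqref{Twist}, left multiplication by $c_k$ is the operator $\gamma^{p^k}(\gamma')^{-p^k}$. So left multiplication by $c_k-1$ has norm at most $\mu^{p^k}$. By \eqref{BCH}, $c_k\equiv h^{p^{n+k}}$ modulo $H_{2n+2k}$, so the difference of these two elements lies in $\fm_n^{p^{n+2k}}$. Hence left multiplication by $(h^{p^n}-1)^{p^k}$ also has norm at most $\mu^{p^k}$. Letting $\mu$ tend to $\lambda$, we obtain
\[\rho(h^{p^n}-1\mid J/pJ)\leq\lambda.\]

Now $R$ is a finitely generated torsionfree left module over the prime Noetherian ring $R_n$, so it embeds in a free module of finite rank \cite[\S3.4]{MCR}. As $J$ contains a regular element, $R$ embeds in a finite direct sum of copies of $J$. Lemma \ref{Radius}(b) gives $\rho(h^{p^n}-1\mid R/pR)\leq\lambda$. Finally $\fm_n\subseteq\fm_0^{p^n}$, so the $\fm_0$-adic norm on $R/pR$ is at most the $p^n$-th power of the $\fm_n$-adic norm. Since $h^{p^n}-1=(h-1)^{p^n}$ in $R/pR$, the result follows.
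\end{proof}

\subsection{Proof of Theorem \ref{Second}(a)}\label{Centre}
First let $G$ be uniform, and take $H=G$ and $R=\Lambda_G$. If $g\in E_n$, then Proposition \ref{Growth} and \S\ref{Unif} show that $\phi_\xi(g)\in p^nL_G$ for all $\xi\in L_G$. Hence $\bigcap E_n=Z$.

Let $z$ be central in $Q(\Lambda_G)=\bigoplus_{g\in G/G_n}Q_ng$. Each component of $z$ is fixed by $G_n$, and $Q_n$ is a skewfield, so $z\in Q(\Lambda_{E_n})$. Therefore the non-zero ideal $I=\{a\in\Lambda_G:az\in\Lambda_G\}$ is controlled by every $E_n$. By Lemma \ref{Control}(a) there is a non-zero $a\in I_Z$, and then $az\in\bigcap\Lambda_{E_n}=\Lambda_Z$.

In general, let $U$ be an open normal uniform subgroup of index $e$, with centre $Z$. Write a central element as $z=\sum_{g\in G/U}v_gg$ with $v_g\in Q(\Lambda_U)$. Each $v_gg$ centralises $Q(\Lambda_U)$. So $g$ commutes with $v_g$, and $(v_gg)^e\in Q(\Lambda_Z)$ by the uniform case. Choose a non-zero $G$-invariant $f\in\Lambda_Z$ with $(fv_gg)^e\in\Lambda_Z$ for all $g$. Then $w=fv_g$ satisfies $w\Lambda_U=\Lambda_Uw$ and $w^e\in\Lambda_U$, so $\sum_{i<e}w^i\Lambda_U$ is an order which contains $\Lambda_U$ and is equivalent to it. But $\Lambda_U$ is a maximal order \cite[Lemma 4.1]{A1}. Hence $w\in\Lambda_U$ and $fz\in\Lambda_G$. \qed

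\section{Non-zero prime ideals}\label{SecPrimes}

\subsection{Theorem}\label{Dich}
\emph{Let $G$ be uniform with centre $Z$, and let $P$ be a prime ideal of $\Lambda_G$ with $p\notin P$. If no non-trivial closed normal subgroup of $G$ acts finitely on $\Lambda_G/P$, then $Z$ controls $P$.}

\medskip
The proof occupies \S\S\ref{Reduce}--\ref{End}.

\subsection{A reduction}\label{Reduce}
We use induction on the Goldie rank of $P$, which is the maximal number of non-zero orthogonal idempotents in $Q(\Lambda_G/P)$. Suppose that $P_V$ is not prime for some open normal $V$, and choose $k$ with $G_k\subseteq V$. By Lemma \ref{Control} we have inclusions of semisimple rings
\[Q(\Lambda_{G_k}/P_{G_k})\subseteq Q(\Lambda_V/P_V)\subseteq Q(\Lambda_G/P),\]
and the middle one is not simple. So some minimal prime $P'$ over $P_{G_k}$ has smaller Goldie rank than $P$.

As $P_{G_k}$ is the intersection of the conjugates of $P'$, we have $p\notin P'$. Any non-trivial closed normal subgroup of $G_k$ contains a non-trivial closed normal subgroup of $G$. If the latter acted finitely modulo $P'$, it would do so modulo every conjugate of $P'$, and hence modulo $P$. So induction applies, and $Z\cap G_k$ controls $P'$. In particular $P'$ is $G$-stable, so $P_{G_k}=P'\subseteq P_Z\Lambda_G$. The ideal $P_Z\Lambda_G$ is prime by Proposition \ref{Control}, and it equals $P$ by Lemma \ref{Control}(c).

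We may therefore assume that $P_V$ is prime for all open normal $V$. Choose an isolated normal subgroup $H$ of least dimension which controls $P$. By Lemma \ref{Control}(d), the results of \S\ref{SecInner} apply to $R:=\Lambda_H/P_H$. The closed normal subgroup $E:=\bigcap E_n$ controls $P_H$ by Lemmas \ref{En} and \ref{Control}(a), so it controls $P$. By the choice of $H$,
\[E\mbox{ is open in }H.\]
Put $\fg=\cL(G)$, $\fh=\cL(H)$ and $\fn=[\fg,\fh]$, and let $N$ be the isolated subgroup with Lie algebra $\fn$. We must show that $\fn=0$.

\subsection{Logarithms and derivations}\label{Log}
From now on $\|\cdot\|$ is the $p$-adic norm on the Banach algebra $\cR:=R[1/p]$, with unit ball $R$.

\begin{lem}
For some $k$, the image of $N_k$ in $R$ lies in $1+pR$.
\end{lem}
\begin{proof}
Let $H^*$ be the kernel of $H\to(R/pR)^\times$. Let $g\in E$ and $\xi\in L_G$. By Proposition \ref{Growth} and Lemma \ref{Radius}(c), $\exp\phi_\xi(g)-1$ is nilpotent in $R/pR$. So a $p$-power of $\exp\phi_\xi(g)$ lies in $H^*$, and $\phi_\xi(g)\in\cL(H^*)$. Since $E$ is open in $H$, we get $[\xi,x]=\lim p^{-m}\phi_\xi(\exp p^mx)\in\cL(H^*)$ for all $x\in\fh$.
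\end{proof}

By the topological Nakayama lemma, it follows that
\begin{equation}\label{Finite}
R\mbox{ is finitely generated over }\Lambda_{H'}\mbox{ if }H'\leq H\mbox{ is closed and }\cL(H')+\fn=\fh.
\end{equation}
Also $N_{k+i}$ maps into $1+p^{i+1}R$ for all $i$. For $y\in\fn$ and large $m$, let $y_m$ be the image of $\exp(p^my)$ in $R$, and put
\[\iota(y):=p^{-m}\log y_m=\lim_{l\to\infty}p^{-l}(y_l-1)\in\cR.\]
By the Campbell--Hausdorff formula, $\iota:\fn\to\cR$ is a $G$-equivariant homomorphism of $\Qp$-Lie algebras.

Let $\xi\in L_G$ and $\gamma_m=\exp(p^m\xi)$. Since $(G_m,H)\subseteq N_m$, the operator $\gamma_m-1$ on $\cR$ has norm at most $p^{k-m-1}$ for $m\geq k$. So for large $m$ we obtain a bounded derivation of $\cR$,
\[\delta_\xi:=p^{-m}\log\gamma_m=\lim_{l\to\infty}p^{-l}(\gamma_l-1).\]
The limit is in the operator norm. Hence $p^k\delta_\xi:R\to R$ is also continuous for the profinite topology. By equivariance and \eqref{BCH},
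\begin{equation}\label{Delta}
\delta_\xi(\iota(y))=\iota([\xi,y]),\qquad\delta_\xi(g)=\iota(\phi_\xi(g))\,g\qquad(y\in\fn,\ g\in H).
\end{equation}

The hypothesis on $P$ will be used in the following form.

\subsection{Lemma}\label{Alg}
\emph{Let $\fa$ be an ideal of $\fg$.
\begin{enumerate}[{(}a{)}]
\item If $\fa\subseteq\fn$ and $\iota(\fa)$ generates a finite dimensional $\Qp$-algebra, then $\fa=0$.
\item If $\fa$ is abelian, $y\in\fa\cap\fn$ and $\iota(y)$ is algebraic over $\Qp$, then $y=0$.
\end{enumerate}}
\begin{proof}
(a) Let $B$ be this algebra. For large $m$ the normal subgroup $\exp(p^m(\fa\cap L_G))$ maps into $B\cap R$, which is finitely generated over $\Zp$. So it acts finitely on $\Lambda_G/P$, and is trivial.

(b) The elements $y$ with this property form a $G$-stable subspace, hence an ideal of $\fg$, and (a) applies to it.
\end{proof}

\subsection{Nilpotent derivations}\label{Nilp}
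Fix $\xi\in L_G$ and write $\delta=\delta_\xi$.

\begin{lem}
Let $\fh'$ be a subalgebra of $\fh$ which is stable under $\ad\xi$ and on which $\ad\xi$ is nilpotent. Let $H'$ be its isolated subgroup and $R'_n$ the image of $\Lambda_{H'_n}$ in $R$. There are positive numbers $\epsilon_n\to0$ such that, for all large $n$,
\[\|\delta^m(x)\|\leq\epsilon_n^m\quad\mbox{for all }x\in R'_n\mbox{ and }m\geq0.\]
\end{lem}
\begin{proof}
Choose $d\geq1$ with $(\ad\xi)^d\fh'=0$, and a bound $C\geq1$ for the norm on $\iota(\fn\cap L_G)$. Put $\epsilon_n=(Cp^{-n})^{1/d}$, and assume that $\epsilon_n\leq1$. By continuity we may suppose that $x\in H'_n$. Then $\phi_\xi(x)\in\fh'\cap\fn\cap p^nL_G$. So $a_i:=\iota((\ad\xi)^i\phi_\xi(x))$ has norm at most $\epsilon_n^d$, and vanishes for $i\geq d$. By \eqref{Delta}, $\delta^m(x)$ is a sum of terms $a_{i_1}\cdots a_{i_l}x$ with $\sum_s(i_s+1)=m$. In each non-zero term, $ld\geq m$.
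\end{proof}

\begin{prop}
Suppose that $\ad\xi$ is nilpotent on $\fh$. Let $g\in E$, and suppose that $y:=\phi_\xi(g)$ lies in an abelian ideal of $\fg$ and satisfies $[\xi,y]=0$. Then $y=0$.
\end{prop}
\begin{proof}
Take $n$ large, and $u,J,J'$ as in Lemma \ref{Ideals}. Since $R$ is finitely generated over $R_n$, the norms on $J[1/p]$ and $J'[1/p]$ induced from $\cR$ are equivalent to those with unit balls $J$ and $J'$. So these spaces are closed in $\cR$, they are $\delta$-stable, and multiplication by $u$ is an isomorphism of Banach spaces between them. By the lemma, $\delta$ has spectral radius at most $\epsilon_n$ on both.

Let $\delta'$ be the operator $ux\mapsto u\delta(x)$ on $J[1/p]$. Applying \eqref{Twist} to $\gamma_m$ and passing to the limit gives
\[\delta(ux)=\iota(y)ux+u\delta(x).\]
Thus $\delta-\delta'$ is left multiplication by $\iota(y)$. This commutes with $\delta$, since $\delta(\iota(y))=0$. So $\delta$ and $\delta'$ commute, and by the binomial theorem $\delta-\delta'$ has spectral radius at most $\epsilon_n$.

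Choose a regular element $a\in J$. It is regular in $R$, so by the Artin--Rees lemma there is $c>0$ with $\|xa\|\geq c\|x\|$ on $\cR$. Hence $\lim_m\|\iota(y)^m\|^{1/m}\leq\epsilon_n$. This holds for all large $n$, so $\iota(y)$ is nilpotent by Lemma \ref{Radius}(c). Now apply Lemma \ref{Alg}(b).
\end{proof}

\subsection{Proposition}\label{Ab}
\emph{The Lie algebra $\fh$ is abelian.}
\begin{proof}
Let $\fu$ be the largest nilpotent ideal of $\fh$. Both $\fu$ and its centre are ideals of $\fg$, and each element of $\fu$ acts nilpotently on $\fh$. Let $\xi\in L_G$ lie in the second centre of $\fu$, and let $x\in\fu$ be so small that $\exp x\in E$. Then $\phi_\xi(\exp x)=[\xi,x]$ is central in $\fu$, so it vanishes by Proposition \ref{Nilp}. Thus the second centre of $\fu$ equals its centre, and $\fu$ is abelian.

The same proposition now gives $\phi_\xi(g)=0$ for all $\xi\in\fu\cap L_G$ and $g\in E$. So $\fu$ is central in $\fh$. The radical of $\fh$ has derived algebra inside $\fu$, so it is nilpotent and equals $\fu$. Hence $\fh=\fs\oplus\fu$, where $\fs=[\fh,\fh]\subseteq\fn$ is a semisimple ideal of $\fg$.

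By \eqref{Finite}, the prime ring $R$ is a finitely generated module over a central subring. So $\cR$ embeds in a matrix algebra over an algebraically closed field containing $\Qp$. Every finite dimensional representation of $\fs$ over such a field is defined over a finite extension of $\Qp$, by highest weight theory. Thus $\iota(\fs)$ generates a finite dimensional $\Qp$-algebra, and $\fs=0$ by Lemma \ref{Alg}(a).
\end{proof}

\subsection{End of the proof of Theorem \ref{Dich}}\label{End}
Fix $\xi\in L_G$ and write $\delta=\delta_\xi$. Let $\fh=\fh'\oplus\fh''$ be the Fitting decomposition, so that $\ad\xi$ is nilpotent on $\fh'$ and invertible on $\fh''$. Note that $\fh''\subseteq\fn$. We claim that $\fh''=0$, and suppose not.

By Proposition \ref{Ab}, $R$ is a commutative domain. Let $\overline Q$ be an algebraic closure of $Q(R)$. The derivation $\delta$ extends uniquely to $\overline Q$, and kills the elements which are algebraic over $\Qp$. A discrete valuation centred on a minimal prime over $pR$ gives an absolute value $|\cdot|$ on $\overline Q$ which extends that of $\Qp$ and satisfies $|x|\leq\|x\|$ on $\cR$.

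Let $K\subseteq\overline Q$ be a finite extension of $\Qp$ containing the eigenvalues of $\ad\xi$. With $H'$ and $R'_n$ as in Lemma \ref{Nilp}, let $A_n$ be the $K$-span of $R'_n$ and let $F_n$ be its field of fractions. By \eqref{Finite}, $R$ is finitely generated over $R'_n$, so $R'_n[1/p]$ is closed in $\cR$. It is therefore $\delta$-stable and contains $\iota(\fh'\cap\fn)$.

By Lemma \ref{Alg}(b), $\iota(\fh'')\neq0$. So its $K$-span contains some $w\neq0$ with $\delta w=\alpha w$ and $\alpha\in K^\times$. The element $w$ is algebraic over $F_0$, and its conjugates over $F_0$ satisfy the same equation. Their product $w_0\in F_0^\times$ satisfies
\[\delta w_0=\beta w_0,\]
where $\beta\in K^\times$ is a positive integer multiple of $\alpha$.

Take $n$ large. The field $F_0$ has an $F_n$-basis consisting of elements $g\in H'$. For these, $\delta g=\iota([\xi,\log g])g$ with $\iota([\xi,\log g])\in A_n$. Expand $w_0$ in this basis and compare coefficients. We find $a\in F_n^\times$ and $y_n\in\fh'\cap\fn\cap L_G$ with
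\[\delta a/a=\beta-\iota(y_n).\]
Put $t=(p^2\epsilon_n)^{-1}$. By Lemma \ref{Nilp}, the ring homomorphism $x\mapsto\sum_m\delta^m(x)T^m/m!$ sends $A_n$ to power series which converge on the closed disc of radius $t$. By Gauss's lemma,
\[|x|_t:=\max_m|\delta^m(x)/m!|\,t^m\]
is an absolute value on $A_n$, and it extends to $F_n$. For $x\in A_n$ we have $|x|\leq|x|_t$ and $|\delta x|_t\leq|x|_t/t$. Writing $a$ as a quotient of elements of $A_n$, we deduce that
\[|\beta-\iota(y_n)|\leq|\beta-\iota(y_n)|_t=|\delta a/a|_t\leq p^2\epsilon_n.\]
As $\epsilon_n\to0$ and $\fn\cap L_G$ is compact, $\beta=\iota(y)$ for some $y\in\fn$. Since $\beta$ is non-zero and algebraic over $\Qp$, this contradicts Lemma \ref{Alg}(b). The claim is proved.

So $\ad\xi$ is nilpotent on $\fh$. If it is non-zero there, we can choose $x\in\fh$ with $\exp x\in E$, $[\xi,x]\neq0$ and $[\xi,[\xi,x]]=0$. As $\phi_\xi(\exp x)=[\xi,x]$, this contradicts Proposition \ref{Nilp}. Hence $[\fg,\fh]=0$ and $H\subseteq Z$. \qed

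\subsection{Corollary}\label{Three}
\emph{Let $G$ be uniform with centre $Z$, and let $P$ be a non-zero prime ideal of $\Lambda_G$. Then at least one of the following holds.
\begin{enumerate}[{(}a{)}]
\item $P\cap\Lambda_Z\neq0$.
\item Some closed normal subgroup whose Lie algebra is a non-central abelian minimal ideal acts trivially on $\Lambda_G/P$.
\item Some closed normal subgroup with simple Lie algebra acts finitely on $\Lambda_G/P$.
\end{enumerate}}
\begin{proof}
Suppose that (a) fails, so that $p\notin P$. By Theorem \ref{Dich}, a closed normal subgroup $N\neq1$ acts finitely. Shrinking $N$, we may assume that $\cL(N)$ is a minimal ideal. It is then simple or abelian, and it is not central because (a) fails.

Suppose that it is abelian. By Lemma \ref{Control}(b), $\Lambda_N/P_N$ is an order in a finite product of finite extensions of $\Qp$. Such a $\Zp$-algebra has only finitely many automorphisms, so some $G_m$ centralises it. The closed normal subgroup generated by $(G_m,N)$ then acts trivially on $\Lambda_G/P$. It is non-trivial, so its Lie algebra is $\cL(N)$.
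\end{proof}

\subsection{Proof of Theorem \ref{Second}(b)}\label{Cideals}
Each listed element $w$ is normal, and we check that $D=\Lambda_G/w\Lambda_G$ is a domain. For $w\in\Lambda_Z$ this follows from Proposition \ref{Control}, unless $D=\Omega_G$, when it is clear. Let $w=\Phi_{p^i}(c)$, and let $C$ be the isolated subgroup generated by $c$. If $i=0$ then $D=\Lambda_{G/C}$. If $i>0$, then $\pi=c-1$ is normal in $D$ and is regular by flatness. Moreover $\bigcap\pi^mD=0$ and $D/\pi D=\Omega_{G/C}$ is a domain, so $D$ is a domain. Thus each $w\Lambda_G$ is a prime c-ideal.

Conversely, if $P$ is a prime c-ideal then $j(\Lambda_G/P)=1$. By Corollary \ref{Three} and (G4), $P$ contains either a non-zero element of $\Lambda_Z$ or some $c^{p^m}-1$, with $c$ as in the statement. Factorising, we see that $P$ contains one of the elements $w$. By (G2), every proper factor ring of the domain $\Lambda_G/w\Lambda_G$ has grade at least two. Hence $P=w\Lambda_G$. \qed

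\section{From subquotients to submodules}\label{SecMod}

\subsection{Abelian normal subgroups}\label{Abelian}
Here and in \S\ref{Simple}, $G$ is uniform with $(G,G)\subseteq G_2$, and $M$ is a non-zero finitely generated $\Lambda_G$-module of grade $j$. All grades are taken over $\Lambda_G$. Write $H_i(N,X)=\Tor_i^{\Lambda_N}(\Zp,X)$. If $N$ is uniform of dimension $r$ and $\cL(N)$ is abelian or simple, then Lazard's duality theorem \cite[V.2.5.8]{La} shows that $\Ext^i_{\Lambda_N}(\Zp,\Lambda_N)$ is the trivial module $\Zp$ for $i=r$ and is zero otherwise. Dualising a finite free resolution of $\Zp$ gives
\begin{equation}\label{PD}
H_r(N,X)\cong X^N
\end{equation}
as abelian groups, for every $\Lambda_N$-module $X$.

\begin{prop}
Let $N$ be an isolated abelian normal subgroup of $G$. If $N$ acts trivially on a subquotient of $M$ of grade $j$, then $M^N\neq0$.
\end{prop}
\begin{proof}
Let $I$ be the kernel of $\Lambda_G\to\Lambda_{G/N}$. The $I$-adic filtration is complete, and by flatness its graded ring is
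\[\Gamma=\bigoplus_{k\geq0}\Sym^k_{\Zp}(N)\otimes_{\Zp}\Lambda_{G/N},\]
with multiplication twisted by the action of $G/N$ on $N$. Filter each homogeneous component by the powers of the maximal ideal of $\Lambda_{G/N}$. These filtrations are complete. As $(G,G)\subseteq G_2$, the resulting bigraded ring is a polynomial ring over $\Fp$. So $\Gamma$ is Noetherian, and the $I$-adic filtration is Zariskian.

Let $V$ be a finitely generated module with $j(V/IV)>j$. We claim that $j(H_i(N,V))>j$ for all $i$. Choose a resolution $F_\bullet\to V$ by finitely generated filtered free modules such that $\gr F_\bullet$ resolves $\gr V$. The complex $\Lambda_{G/N}\otimes_{\Lambda_G}F_\bullet$ computes $H_\ast(N,V)$, and its terms have finite filtrations. So $H_i(N,V)$ has a finite filtration whose factors are subquotients of homogeneous components of $\Tor_i^\Gamma(\Lambda_{G/N},\gr V)$. This is computed by the $G$-equivariant Koszul complex $\bigwedge^\bullet N\otimes_{\Zp}\gr V$. The components of that complex are quotients of the modules
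\[\textstyle\bigwedge^iN\otimes_{\Zp}\Sym^k(N)\otimes_{\Zp}V/IV,\]
which have grade $>j$ by (G3). The claim follows.

By hypothesis, $j(M'/IM')=j$ for some submodule $M'$ of $M$. By (G2), after replacing $M'$ by some $I^kM'$, we may assume in addition that $V:=IM'$ satisfies $j(V/IV)>j$. Put $r=\dim N$, and consider the exact sequence
\[H_r(N,M')\longrightarrow H_r(N,M'/V)\longrightarrow H_{r-1}(N,V).\]
The middle term is $\bigwedge^rN\otimes_{\Zp}M'/V$, which has grade $j$, while the last term has grade $>j$. So the first term is non-zero, and \eqref{PD} completes the proof.
\end{proof}

\subsection{Simple direct factors}\label{Simple}
We recall some properties of microlocalisation from \cite[Chapter IV]{LVO} and \cite[\S4]{AWZ}. Let $A$ be a complete filtered ring such that $\gr A$ is a commutative Noetherian domain, and let $T$ be a multiplicative set of non-zero homogeneous elements of $\gr A$. There is a complete filtered ring $Q_T(A)$, functorial in $(A,T)$ and flat over $A$ on both sides, whose graded ring is $T^{-1}\gr A$. If $X$ is a module with a good filtration, then $Q_T(A)\otimes_AX$ has a complete filtration with graded module $T^{-1}\gr X$.

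\begin{prop}
Suppose that $G=S\times G'$ with $\cL(S)$ simple, and that $M$ has no $p$-torsion. If $S$ acts trivially on a subquotient $W$ of $M$ of grade $j$, then $M^S\neq0$.
\end{prop}
\begin{proof}
Filter $\Lambda_G$, $\Lambda_{G'}$ and their modules by the powers of the maximal ideals. Then $\gr\Lambda_G=(\gr\Lambda_{G'})[X_1,\ldots,X_r]$, where $X_i$ is the symbol of $s_i-1$ for a minimal generating set $s_1,\ldots,s_r$ of $S$. The grade of a module is the codimension of the support of its graded module \cite[Chapter III]{LVO}. Choose a prime $\fp$ of height $j$ in the support of $\gr W$. It is homogeneous, it contains $X_1,\ldots,X_r$, and it is minimal in the support of $\gr M$.

Let $T$ be the set of homogeneous elements outside $\fp$, and let $T'=T\cap\gr\Lambda_{G'}$. Then $T'$ is also the image of $T$ under the projection to $\gr\Lambda_{G'}$. Put $\cE=Q_T(\Lambda_G)$ and $\cE'=Q_{T'}(\Lambda_{G'})$. We have maps $\cE'\to\cE\to\cE'$ whose composite is the identity, and the image of the first commutes with $\Lambda_S$. Passing to graded rings shows that the $s_i-1$ generate the kernel of the second map, as a left ideal and as a right ideal. Thus
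\begin{equation}\label{Coinv}
\Zp\otimes_{\Lambda_S}\cE\cong\cE'\cong\cE\otimes_{\Lambda_S}\Zp.
\end{equation}

Put $\widetilde M=\cE\otimes_{\Lambda_G}M$. Its graded module has a finite filtration whose factors are shifts of $T^{-1}(\gr\Lambda_G/\fp)$. These are simple as graded $\gr\cE'$-modules, because $\fp$ contains the $X_i$. By completeness, $\widetilde M$ has finite length over $\cE'$. It has no $p$-torsion, so $p$ acts bijectively on all of its $\cE'$-subquotients. Also $\cE\otimes_{\Lambda_G}W$ is a non-zero subquotient of $\widetilde M$, on which $S$ acts trivially by \eqref{Coinv}.

Consider composition series for the commuting actions of $\Lambda_S$ and $\cE'$. The $\Lambda_S$-torsion submodule $Y$ of $\widetilde M$ is stable under both. Each non-zero element of $\Lambda_S$ acts injectively on $\widetilde M/Y$. By finite length it acts bijectively on every composition factor of $\widetilde M/Y$. By the Jordan--H\"older theorem, $S$ must therefore act trivially on some composition factor of $Y$.

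Since $Y$ is finitely generated over $\cE'$ and $\Lambda_S$ is an Ore domain, the ideal $\fa=\Ann_{\Lambda_S}(Y)$ is non-zero. The group $S$ has trivial centre, and its non-trivial closed normal subgroups are open. So by Theorem \ref{Dich}, every non-zero prime ideal of $\Lambda_S[1/p]$ has finite codimension, and hence $(\Lambda_S/\fa)[1/p]$ is finite dimensional. This algebra is semisimple, because continuous finite dimensional representations of $S$ over $\Qp$ are semisimple by the theorems of Weyl and Maschke. Thus $Y$ is a semisimple $\Lambda_S[1/p]$-module, and $\widetilde M^S\neq0$.

Finally let $F_\bullet\to M$ be a free resolution over $\Lambda_G$. Then $\cE\otimes_{\Lambda_G}F_\bullet$ is a resolution of $\widetilde M$ by flat $\Lambda_S$-modules. By \eqref{Coinv} and the flatness of $\cE'$,
\[H_r(S,\widetilde M)\cong H_r(\cE'\otimes_{\Lambda_G}F_\bullet)\cong\cE'\otimes_{\Lambda_{G'}}H_r(S,M).\]
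Applying \eqref{PD} at both ends gives $M^S\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}\label{Proof}
If $q_j(X)$ is isomorphic to a non-zero subquotient of $q_j(M)$, then $X$ and $M$ have a common subquotient of grade $j$. So $q_j(M)$ is completely faithful if and only if every subquotient of $M$ of grade $j$ is faithful. Let $U$ be the open normal uniform subgroup whose centre is $Z$. Recall that a simple ideal of a Lie algebra is a direct factor.

Suppose that one of the three conditions fails. We first find an open normal uniform subgroup $V$ and a non-zero unfaithful $\Lambda_V$-submodule $X$ of $M$.
\begin{itemize}
\item If (a) fails, take $V=U$, and let $X$ be the kernel of a suitable non-zero element of $\Lambda_Z$.
\item If (b) fails for $N$, take $V=U$ and $X=M^{N'}$, where $N'$ is an open subgroup of $N$ which is a normal subgroup of $U$.
\item If (c) fails for $S$, let $D\neq0$ be a $\Lambda_S$-submodule which is finitely generated over $\Zp$. Choose an open subgroup $S'\times G'$ of $G$ with $S'$ open in $S$. Then $X=\Lambda_{G'}D$ is a $\Lambda_{S'\times G'}$-submodule on which $S'$ acts finitely. Take any $V\subseteq S'\times G'$.
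\end{itemize}
In the last two cases, (G4) and purity show that the ideal concerned has dimension at most $j$. This proves the final assertion of the theorem. In every case, the $\Lambda_G$-submodule $\sum_{g\in G/V}gX$ has grade $j$, and it is killed by the intersection of the finitely many conjugates of $\Ann_{\Lambda_V}(X)$. This intersection is non-zero because $\Lambda_V$ is a domain. So $q_j(M)$ is not completely faithful.

Conversely, assume (a), (b) and (c), and suppose that $W$ is an unfaithful subquotient of $M$ of grade $j$. Since $G$ has no non-trivial finite normal subgroup, $\Lambda_G$ is prime \cite{AB1}. By Lemma \ref{Control}(c), $W$ is unfaithful over $\Lambda_U$, so we may assume that $G=U$. The annihilator of $W$ contains a product of non-zero primes. Replacing $W$ by a subquotient, we may assume that $W$ is non-zero, pure of grade $j$, and killed by a non-zero prime $P$. We go through the cases of Corollary \ref{Three}.

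If $f\in\Lambda_Z$ is non-zero, then $j(M'/fM')>j$ for every submodule $M'$ of $M$, by (a) and (G2). So $f$ kills no subquotient of $M$ of grade $j$. This rules out the first case, and also shows that $W$ has no $p$-torsion.

In the second case an abelian normal subgroup $N$ acts trivially on $W$. Replace $G$ by $G_m$ and $N$ by $N\cap G_m$ for large $m$. Then $N$ is isolated and $(G,G)\subseteq G_2$. Proposition \ref{Abelian} gives $M^N\neq0$, contrary to (b).

In the third case, after shrinking $G$, we may assume that $(G,G)\subseteq G_2$ and $G=S\times G'$, where $\cL(S)$ is simple and $S$ acts finitely on $W$. Let $D$ be a non-zero cyclic $\Lambda_S$-submodule of $W$, and make it a lattice for $G$ by letting $G'$ act trivially. The module $M_1=\Hom_{\Zp}(D,M)$ has no $p$-torsion, and has grade $j$ by (G3). The group $S$ acts trivially on its subquotient $W_1=\Hom_{\Lambda_S}(D,W)$. Evaluation is a non-zero homomorphism $D\otimes_{\Zp}W_1\to W$, so $j(W_1)=j$ by the purity of $W$. Proposition \ref{Simple} now gives $\Hom_{\Lambda_S}(D,M)=M_1^S\neq0$, contrary to (c). \qed

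\begin{proof}[Proof of Corollary \ref{Main}]
Only the last statement of (b) is not immediate. Let $N$ be the isolated subgroup of $U$ attached to a non-central minimal ideal of dimension $r$, and let $M=\Lambda_G\otimes_{\Lambda_U}\Lambda_{U/N}$. As a $\Lambda_U$-module, $M$ is a finite direct sum of domains $\Lambda_{U/gNg^{-1}}$. Each of these is pure of grade $r$, and contains $\Lambda_Z$ because $Z\cap gNg^{-1}=1$. So $M$ is pure of grade $r$ and torsionfree over $\Lambda_Z$, but $M^N\neq0$. Thus (b) or (c) of the theorem fails.
\end{proof}

\end{document}
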